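\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\kbar}{\bar{\kappa}}

\begin{document}

\title{Rational unicuspidal plane curves of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H50, 14J26, 14R05, 57K41}
\keywords{Rational cuspidal curves, Orevkov curves, Negativity Conjecture, lattice embeddings, characteristic vectors}

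\begin{abstract}
We prove that a rational unicuspidal curve in the complex projective plane whose complement is of log general type is one of the curves constructed by Orevkov. Together with the results of Kashiwara and Tono in smaller logarithmic Kodaira dimension, this completes the classification of rational unicuspidal plane curves, with no restriction on the degree or on the number of Puiseux pairs. In particular, Palka's Negativity Conjecture holds for plane curves with one cusp.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible algebraic curve $C\subset\CP^2$ that is homeomorphic to $S^2$ is called a \emph{rational cuspidal curve}. It is \emph{unicuspidal} if it has exactly one singular point. Classifying these curves is a long-standing problem. Their complements are $\mathbb{Q}$-homology planes, and they have been studied both through the theory of open surfaces \cite{Orevkov,Palka,PP1,PP2,KP} and through low-dimensional topology \cite{FLMN1,BL,GS}.

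Let $C$ be a rational unicuspidal curve of degree $d$. Let $\pi:X\to\CP^2$ be the shortest sequence of blow-ups for which the reduced total transform $D$ of $C$ has simple normal crossings, and let $E\subset D$ be the strict transform of $C$. The two basic invariants are
\[
\kbar:=\kappa(X,K_X+D)\qquad\text{and}\qquad k:=-E^2 .
\]
The first is the logarithmic Kodaira dimension of $\CP^2-C$, and $C$ is \emph{of log general type} if $\kbar=2$.

The only known unicuspidal curves of log general type are the two series found by Orevkov \cite{Orevkov}. If $f_j$ denotes the $j$-th Fibonacci number, their degrees are $f_{4j+2}$ and $2f_{4j+2}$, and their cusps have multiplicities $f_{4j}$ and $2f_{4j}$, respectively, where $j\geq1$. We call them the \emph{Orevkov curves}. The following results are known.

\begin{theorem}\label{thm:known}
Let $C\subset\CP^2$ be a rational unicuspidal curve.
\begin{enumerate}[label=\textup{(\alph*)}]
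\item \textup{\cite{Tsunoda,Orevkov}} We have $\kbar\neq0$.
\item \textup{\cite{MT}} If $\CP^2-C$ contains a curve isomorphic to $\C$, then $\kbar\leq1$.
\item \textup{\cite{Tono2}} If $\kbar=2$ and $k=2$, then $C$ is projectively equivalent to an Orevkov curve.
\end{enumerate}
\end{theorem}

The curves with $\kbar=-\infty$ were classified by Kashiwara \cite{Kashiwara}, and those with $\kbar=1$ by Tono \cite{Tono1}. The remaining problem is whether there are curves with $\kbar=2$ other than Orevkov's.

Previous work on this problem requires an additional hypothesis. The possible cusp types were determined by Fern\'andez de Bobadilla--Luengo--Melle-Hern\'andez--N\'emethi \cite{FLMN2} for one Puiseux pair, by Liu \cite{Liu} and Bodn\'ar \cite{Bodnar} for two pairs, and by DeVleming--Singh \cite{DS} for $d\leq30$. Palka--Pe\l ka \cite{PP1,PP2} classified all rational cuspidal curves of log general type under the assumption of Palka's \emph{Negativity Conjecture} \cite{Palka}, which for such curves asserts that $\kappa(X,K_X+\frac12D)=-\infty$. The only unicuspidal curves in their list are the Orevkov curves.

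In this paper, we solve the problem unconditionally. Let $\beta_0<\dots<\beta_g$ be the minimal generators of the semigroup of the cusp, so that $g$ is the number of Puiseux pairs, and put
\[
n:=\gcd(\beta_0,\dots,\beta_{g-1}),\qquad \beta:=\beta_g .
\]
Our first main result restricts the last Puiseux pair, whatever the preceding pairs may be.

\begin{theorem}\label{thm:main}
Let $C\subset\CP^2$ be a rational unicuspidal curve of degree $d$ with $k\geq3$. Then there is $\phi\in\{1,2\}$ such that
\[
n=k\phi^2+1\qquad\text{and}\qquad \phi d\equiv1\pmod{n^2}.
\]
\end{theorem}

Both values of $\phi$ occur among the curves of \cite{Tono1}. Theorem \ref{thm:main} allows us to find an affine line in the complement of any curve with $k\geq3$, and this gives the classification.

\begin{theorem}\label{thm:classification}
Every rational unicuspidal plane curve of log general type is projectively equivalent to an Orevkov curve.
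\end{theorem}

\begin{corollary}\label{cor:all}
Up to projective equivalence, a rational unicuspidal plane curve is one of Kashiwara's curves \textup{(}$\kbar=-\infty$\textup{)}, one of Tono's curves \textup{(}$\kbar=1$\textup{)}, or an Orevkov curve \textup{(}$\kbar=2$\textup{)}.
\end{corollary}

Daigle--Melle-Hern\'andez \cite{DM} say that $C$ is \emph{of nonnegative type} if its strict transform has nonnegative self-intersection after the shortest sequence of blow-ups that makes it smooth. They observed that all known examples have this property.

\begin{corollary}\label{cor:negativity}
Every rational unicuspidal plane curve is of nonnegative type. If it is of log general type, then it satisfies the Negativity Conjecture.
\end{corollary}

\subsection*{Outline of the proofs}

The starting point is the lattice-theoretic constraint introduced by Jo--Park--Park \cite{JPP} and used by Jo--Park \cite[Proposition 3.1]{JP} to study symplectic $\mathbb{Q}$-homology projective planes. They replace the resolution chains of cyclic quotient singularities by the dual chains and apply Donaldson's theorem, while keeping track of the canonical class. This class becomes the characteristic vector $(3,1,\dots,1)$, which leaves very few possibilities for the embedded chains.

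We apply this idea to the last Puiseux pair of a cusp. The last exceptional curve separates $D$ into the curve $E$, a chain of determinant $n$, and a tree which may have arbitrarily many branching components. The tree has no dual chain, so the constraint of \cite{JPP,JP} does not apply directly. Instead, we write down a unimodular lattice $L$ which depends only on $d$, $n$ and $k$, together with a characteristic vector $\K=(3,1,\dots,1)$.

We show that $L$ is diagonal (Proposition \ref{prop:lattice}) by combining the semigroup theorem of Borodzik--Livingston \cite{BL} with Elkies' theorem \cite{Elkies}. This follows the way in which Ozsv\'ath--Szab\'o \cite{OS} derive Donaldson's theorem from correction terms. For cusps with one Puiseux pair, the corresponding lattice embeddings were studied by Aceto--Golla--Larson--Lecuona \cite{AGLL} in the setting of surgeries on torus knots.

For $k\geq3$, the vector $\K$ and a few of its translates force
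\[
n=k\phi^2+\psi^2,\qquad \phi^2+\psi^2\pm1=3\phi\psi
\]
for some integers $\phi,\psi$. A second application of the semigroup theorem leaves only $(\phi,\psi)=(1,1)$ and $(2,1)$, which proves Theorem \ref{thm:main}. In these two cases, $D$ contains a fiber of a $\CP^1$-fibration of the kind studied in \cite{DM}. The affine line needed for Theorem \ref{thm:classification} lies in another fiber.

\smallskip

We mention two further questions. The proof of Theorem \ref{thm:main} uses only the genus formula and the semigroup theorem, whereas that of Theorem \ref{thm:classification} uses algebraic geometry. This leads to the following case of the isotopy problem of Golla--Starkston \cite{GS}.

\begin{question}
Is every symplectic rational unicuspidal curve in $\CP^2$ equisingularly isotopic to one of the curves in Corollary \ref{cor:all}?
\end{question}

A rational cuspidal curve has at most four cusps \cite{KP}. By \cite{PP2}, a positive answer to the next question would complete the classification of all such curves.

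\begin{question}
Does the Negativity Conjecture hold for rational cuspidal plane curves with two, three or four cusps?
\end{question}

The paper is organized as follows. Section \ref{sec:preliminaries} collects the facts we need about lattices, cusps and their semigroups. We prove Theorem \ref{thm:main} in Section \ref{sec:main}, and Theorem \ref{thm:classification} and the corollaries in Section \ref{sec:classification}. Appendix \ref{sec:appendix} contains the proof of Proposition \ref{prop:lattice}.

\section{Preliminaries}\label{sec:preliminaries}

Throughout the paper, $C$ is a rational unicuspidal curve and we keep the notation of the introduction. We write $\N=\{0,1,2,\dots\}$ and $\{x\}=x-\lfloor x\rfloor$.

\subsection{Lattices}

All lattices in Sections \ref{sec:preliminaries} and \ref{sec:main} are positive definite and integral. A vector $\kk$ of a lattice $L$ is \emph{characteristic} if $\kk\cdot x\equiv x^2\pmod 2$ for all $x\in L$. Thus the characteristic vectors of $\Z^M$ are those whose coordinates are all odd. In a unimodular lattice $L$, the characteristic vectors form a single coset of $2L$.

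\begin{theorem}[\cite{Elkies}]\label{thm:Elkies}
Let $L$ be a unimodular lattice of rank $M$. If $\kk^2\geq M$ for every characteristic vector $\kk\in L$, then $L\cong\Z^M$.
\end{theorem}

\begin{lemma}\label{lem:roots}
Let $p\geq5$, and let $x_1,\dots,x_{p-1}\in\Z^M$ satisfy $x_i^2=2$ and $x_i\cdot x_j=1$ for $i\neq j$. Then there are orthonormal vectors $\epsilon_1,\dots,\epsilon_p\in\Z^M$ with $x_i=\epsilon_i-\epsilon_p$.
\end{lemma}

\begin{proof}
Each $x_i$ has two nonzero coordinates, and any two of the vectors share exactly one of them, with the same sign. Four or more distinct, pairwise intersecting two-element sets have a common element.
\end{proof}

\subsection{Weight sequences}\label{subsec:weights}

Let $b$ be the integer with $0<b<n$ and $b\equiv-\beta\pmod n$. It is coprime to $n$. Let $\nu$ be the monomial valuation on $\C\{\xi_1,\xi_2\}$ with $\nu(\xi_1)=n$ and $\nu(\xi_2)=b$. It is the order of vanishing along the last exceptional curve of a sequence of toric blow-ups, with centers $q_1,\dots,q_\rho$. We have $\nu(f)=\sum_iw_i\operatorname{mult}_{q_i}(f)$, where the \emph{weights} $b=w_1\geq\dots\geq w_\rho=1$ are given by the Euclidean algorithm for $(n,b)$. They satisfy
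\begin{equation}\label{eq:weights}
\sum_{i=1}^\rho w_i^2=nb,\qquad \sum_{i=1}^\rho w_i=n+b-1 .
\end{equation}
Write $j\to i$ if $q_j$ is proximate to $q_i$, and $j\to0$ if $q_j$ lies on the strict transform of $\{\xi_1=0\}$. For orthonormal vectors $e_1,\dots,e_\rho$, put $w:=\sum_iw_ie_i$ and
\[
V_0:=-\sum_{j\to0}e_j,\qquad V_i:=e_i-\sum_{j\to i}e_j\quad(1\leq i<\rho).
\]
Then $V_0\cdot w=-n$, and $V_i\cdot w=0$ for $i\geq1$. Let $r\geq2$ be the number of weights equal to $1$, and put $t:=\rho-r$. The following properties can be read off from the Euclidean algorithm and the toric fan.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} We have $j\to t$ exactly for $t<j\leq\rho$, and $V_i=e_i-e_{i+1}$ for $i>t$.
\item\label{W2} If $t>0$, there is exactly one index $t'<t$ for which $V_{t'}$ involves some $e_j$ with $j>t$. We have $j\to t'$ exactly for $t'<j\leq t+1$, and $V_i=e_i-e_{i+1}$ for $t'<i<t$.
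\item\label{W3} The vectors $V_0,\dots,V_{\rho-1}$ form two mutually orthogonal linear chains, in which consecutive vectors have product $-1$. Each chain has determinant $n$. Each begins with one of $V_t,V_{\rho-1}$ and ends with one of $V_0,V_1$.
\end{enumerate}

\subsection{The resolution of the cusp}\label{subsec:resolution}

For the facts in this subsection, see \cite{EN,Wall}. If $T$ is a reduced divisor, let $\det T$ be the determinant of the negative of its intersection matrix, with $\det\emptyset=1$. We denote by $[c_1,\dots,c_j]$ a chain of rational curves with self-intersections $-c_1,\dots,-c_j$.

Let $p_1,p_2,\dots$ be the centers of the blow-ups in $\pi$, and let $m_i$ be the multiplicity of $C$ at $p_i$. Then $\sum_im_i^2=n\beta$, so
\begin{equation}\label{eq:k}
n\beta=d^2+k .
\end{equation}
The exceptional divisor $Q=D-E$ is a tree with $\det Q=1$. Its only $(-1)$-curve is the last exceptional curve $C_0$, which is also the only component meeting $E$. The divisor $Q-C_0$ has two connected components $Q_1$ and $Q_2$, with $\det Q_1=n$ and $\det Q_2=\beta$. Here $Q_1$ is a chain which meets $C_0$ in its first component. The branching components of $Q$ are the curves that complete the resolutions of the first $g-1$ Puiseux pairs.

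A \emph{curvette} of a component $B\subset Q$ is the image under $\pi$ of a smooth germ meeting $Q$ transversely at a point of $B$. For components $B,B'\subset Q$, the multiplicity of $B'$ in the total transform of a curvette of $B$ is
\begin{equation}\label{eq:path}
\det\bigl(Q-(\text{the path from $B$ to $B'$})\bigr).
\end{equation}
This is also the local intersection number of that curvette with a general curvette of $B'$.

Let $\Gamma=\langle\beta_0,\dots,\beta_g\rangle$ be the semigroup of the cusp, and put $\Gamma':=\langle\beta_0/n,\dots,\beta_{g-1}/n\rangle$. Thus $\Gamma'$ is the semigroup of a branch with the first $g-1$ Puiseux pairs, and $\Gamma'=\N$ if $g=1$. Let $\delta$ and $\delta'$ be the numbers of gaps of $\Gamma$ and $\Gamma'$. The largest integer not in $\Gamma'$ is $2\delta'-1$, and
\begin{equation}\label{eq:cable}
\Gamma=\coprod_{i=0}^{n-1}(i\beta+n\Gamma'),\qquad 2\delta=2\delta'n+(n-1)(\beta-1).
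\end{equation}
Combining this with \eqref{eq:k} and the genus formula $2\delta=(d-1)(d-2)$ gives
\begin{equation}\label{eq:genus}
2\delta'n=\beta+n+1-k-3d .
\end{equation}
Note also that $2\leq n\leq m_1<d$.

\subsection{Counting semigroup elements}

For $x\in\Z$, let $N(x)$ and $N'(x)$ be the numbers of elements $\leq x$ in $\Gamma$ and $\Gamma'$. The following theorem was conjectured in \cite{FLMN1} and proved by means of Heegaard Floer correction terms.

\begin{theorem}[{\cite[Theorem 1.1]{BL}}]\label{thm:BL}
For a rational unicuspidal curve of degree $d$, we have $N(ld)=(l+1)(l+2)/2$ for $0\leq l\leq d-2$.
\end{theorem}

The equality is trivial for $l=-1,-2$. Moreover, $N(ld)\leq(l+1)(l+2)/2$ for all $l\in\Z$, since $N(ld)=0$ for $l<0$ and $N(ld)=ld+1-\delta$ for $l\geq d-2$.

For $0\leq J<n$ and $l,x\in\Z$, define
\[
N_J(x):=\sum_{i=0}^{J-1}\left(\left\lfloor\frac{x-i\beta}{n}\right\rfloor+1-\delta'\right),\qquad
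\Phi(l,J):=\frac{(l+1)(l+2)}{2}-N_J(ld).
\]
By \eqref{eq:k} and \eqref{eq:genus}, the integer $\Phi(l,J)$ depends on the curve only through $d$, $n$ and $k$.

\begin{proposition}\label{prop:window}
Let $l\in\Z$ and $0\leq J<n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\Phi(l,J)\geq N'\bigl(\lfloor(ld-J\beta)/n\rfloor\bigr)\geq0$.
\item If $-2\leq l\leq d-2$ and $0<J\beta-ld<3d+k$, then $\Phi(l,J)=0$.
\item If $J\geq1$ and $J\beta-ld\geq3d+k$, then $\Phi(l,J)\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $x_i=\lfloor(ld-i\beta)/n\rfloor$. By \eqref{eq:cable}, $N(ld)=\sum_{i=0}^{n-1}N'(x_i)$. Hence
\[
\Phi(l,J)\geq N(ld)-N_J(ld)=\sum_{i<J}\bigl(N'(x_i)-(x_i+1-\delta')\bigr)+\sum_{i\geq J}N'(x_i),
\]
with equality if $-2\leq l\leq d-2$. All the summands are nonnegative, which proves (a). The second sum vanishes exactly when $ld<J\beta$. For $J\geq1$, the first vanishes exactly when $x_{J-1}\geq2\delta'-1$. By \eqref{eq:genus}, this means $J\beta-ld\leq3d+k-1$. This proves (b) and (c).
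\end{proof}

To compute $\Phi$, put
\[
P(\lambda,\tau):=\frac{(\lambda+1)(\lambda+2)}2-\frac{k\tau(1-\tau)}2,\qquad
S_J(x):=\sum_{i=0}^{J-1}\left(\left\{\frac{x-i\beta}n\right\}-\frac{n-1}{2n}\right).
\]
With $\tau=J/n$, equations \eqref{eq:k} and \eqref{eq:genus} give
\[
N_J(x)=\tau x-\frac{\tau^2(d^2+k)}2+\frac{\tau(3d+k)}2-S_J(x).
\]
Consequently,
\begin{equation}\label{eq:Phi}
\Phi(l,J)=P(\lambda,\tau)+S_J(ld),\qquad J\beta-ld=k\tau-\lambda d,\qquad\text{where }\tau=\frac Jn,\ \lambda=l-\tau d .
\end{equation}

\begin{lemma}\label{lem:Hermite}
Suppose $J\beta\equiv-\iota\pmod n$, where $\iota\in\{\pm1\}$. Then $|S_J(x)|\leq\frac{n-1}{2n}$ for all $x\in\Z$. If $\iota=-1$ and $S_J(x)=-\frac{n-1}{2n}$, then $n$ divides $x$.
\end{lemma}

\begin{proof}
Write $J\beta=cn-\iota$, so that $\gcd(c,J)=1$. Put $\theta=0$ if $\iota=-1$, and $\theta=J-1$ if $\iota=1$. For $0\leq i<J$, we have
\[
\frac{x-i\beta}n+\frac{\theta-\iota i}{nJ}=\frac{Jx+\theta}{nJ}-\frac{ic}J .
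\]
The second term on the left lies in $[0,1/n)$, so it does not affect the integer part. By Hermite's identity, the sum of these integer parts is $\lfloor(Jx+\theta)/n\rfloor$ up to a constant independent of $x$. Since $S_J$ has mean zero over a period, it follows that $S_J(x)=\{(Jx+\theta)/n\}-\frac{n-1}{2n}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section, we assume $k\geq3$. Put $M:=1+\rho+k$, and let $e_0,\dots,e_{\rho+k}$ be the standard basis of $\Z^M\subset\mathbb{R}^M$. We write $x_i=x\cdot e_i$ for the coordinates of $x\in\mathbb{R}^M$. With $w$ as in Section \ref{subsec:weights}, define
\[
u:=de_0+w+e_{\rho+1}+\dots+e_{\rho+k},\qquad \K:=3e_0+e_1+\dots+e_{\rho+k},
\]
and
\[
L_1:=\{x\in\Z^M:x\cdot u\equiv0\pmod n\},\qquad L:=L_1+\Z\cdot\frac un .
\]
Note that $V_i\in L_1$ for all $i$. Our main tool is the following counterpart of the lattice constraint of \cite{JPP,JP}. It is proved in Appendix \ref{sec:appendix}.

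\begin{proposition}\label{prop:lattice}
The group $L$ is a lattice isomorphic to $\Z^M$. The vector $\K$ belongs to $L_1$ and is characteristic in $L$.
\end{proposition}

We first use this proposition to obtain a Diophantine equation, and then exclude all but two of its solutions.

\subsection{The lattice constraint}

The goal of this subsection is the following.

\begin{proposition}\label{prop:fibonacci}
There are coprime integers $\phi\geq1$, $\psi\geq0$ and a sign $\iota\in\{\pm1\}$ such that
\[
n=k\phi^2+\psi^2,\qquad \phi^2+\psi^2-\iota=3\phi\psi,\qquad
\phi d\equiv\psi\pmod n,\qquad \phi^2\beta\equiv-\iota\pmod n .
\]
\end{proposition}

Let $I:=\{t+1,\dots,\rho+k\}$. Then $u_i=1$ for $i\in I$, and $|I|=r+k\geq5$. The differences $e_i-e_j$ with $i,j\in I$ lie in $L$. By Proposition \ref{prop:lattice} and Lemma \ref{lem:roots}, there are orthonormal vectors $\epsilon_i\in L$ $(i\in I)$ with $e_i-e_j=\epsilon_i-\epsilon_j$. Thus
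\[
y:=e_i-\epsilon_i
\]
does not depend on $i\in I$. We have $y\neq0$, because $e_i\cdot u/n\notin\Z$ shows that $e_i\notin L$. Put $\eta:=y^2/2>0$. The equality $(e_i-y)^2=1$ gives
\begin{equation}\label{eq:eta}
y_i=\eta\quad(i\in I).
\end{equation}
Also, $x\cdot y\in\Z$ for all $x\in L_1$. We determine $y$ by pairing it with short characteristic vectors.

\begin{lemma}\label{lem:test}
Let $\kk\in\K+2L_1$ satisfy $\kk^2\leq M+8c$ with $c\in\{1,2\}$, and suppose that $\kk_i=\pm1$ for all $i\in I$. Let $c_\pm$ be the number of $i\in I$ with $\kk_i=\pm1$. Then $\kk\cdot y\in\{0,\pm2\}$. Moreover, $\kk\cdot y\geq0$ if $c_+>c$, and $\kk\cdot y\leq0$ if $c_->c$.
\end{lemma}

\begin{proof}
The vector $\kk$ is characteristic in $L\cong\Z^M$. Hence its coordinates in an orthonormal basis of $L$ are odd, and at most $c$ of them differ from $\pm1$. Among these coordinates are the numbers $\kk\cdot\epsilon_i=\kk_i-\kk\cdot y$ for $i\in I$. All the assertions follow.
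\end{proof}

\begin{lemma}\label{lem:y}
We have $\K\cdot y=2$, $V_t\cdot y=-1$, and $V_i\cdot y=0$ for $i\neq t$. Furthermore,
\begin{equation}\label{eq:linear}
3y_0+y_1+(k-1)\eta=1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $h_i:=V_i\cdot y$. By \ref{W1} and \eqref{eq:eta}, $h_i=0$ for $i>t$. At least one $h_i$ is negative. Indeed, if $h_i\geq0$ for all $i\geq1$, then descending induction from $y_\rho=\eta$ shows that $y_1,\dots,y_\rho$ are positive, and so $h_0<0$.

Apply Lemma \ref{lem:test} to $\K$ and to $\K+2V_i$ for $0\leq i\leq t$. These vectors have square at most $M+16$, and they have $c_+\geq k\geq3$. Hence $\K\cdot y$ and $\K\cdot y+2h_i$ lie in $\{0,2\}$. Since some $h_i$ is negative, we get
\[
\K\cdot y=2,\qquad h_i\in\{0,-1\}\quad\text{for all } i.
\]

Next, let $v:=3e_0+e_1+e_{\rho+1}+\dots+e_{\rho+k-1}$. By \eqref{eq:genus}, $v\cdot u=3d+b+k-1$ is divisible by $n$, so $v\in L_1$. The vector $\K':=\K-2v$ has square $M+8$, and it has $c_-\geq k-1\geq2$ and $c_+\geq r\geq2$. Therefore $\K'\cdot y=0$. This says that $v\cdot y=1$, which is \eqref{eq:linear}.

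It remains to show that $h_i=0$ for $i<t$, since this forces $h_t=-1$. For $i<t$, the vector $\K'+2V_i$ has square at most $M+16$. By \ref{W2}, it has $c_+=r+1$ if $i\neq t'$, and $c_+=r$ if $i=t'$. Lemma \ref{lem:test} therefore gives $2h_i\geq0$, except possibly when $i=t'$ and $r=2$.

Suppose then that $r=2$ and $h_{t'}=-1$, and put $a:=t-t'\geq1$. By \ref{W1} and \ref{W2},
\[
y_{t'+1}=\dots=y_t=2\eta+h_t .
\]
The number $y':=ay_t+\eta-1$ equals $y_{t'}$ if $t'>0$, and it vanishes if $t'=0$. In both cases,
\[
2\eta=y^2\geq(k+2)\eta^2+ay_t^2+y'^2 .
\]
If $h_t=0$, then $(2a+1)\eta=1+y'$, and the right-hand side equals $2\eta+(k-1)\eta^2+(\eta+y')^2$. This is impossible. If $h_t=-1$, the right-hand side is at least
\[
(k+2)\eta^2+(2\eta-1)^2+y'^2=2\eta+(k-3)\eta^2+(3\eta-1)^2+y'^2 .
\]
Hence $\eta=1/3$ and $y'=0$. But $\eta=1/3$ gives $y'=-(a+2)/3$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibonacci}]
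Let $V_0^*,\dots,V_{\rho-1}^*$ be the basis dual to $V_0,\dots,V_{\rho-1}$ in the span of $e_1,\dots,e_\rho$. By Lemma \ref{lem:y}, the projection of $y$ to this span is $-V_t^*$. By \ref{W3} and Cramer's rule, $(V_t^*)^2=J/n$, where $J$ is the determinant of the chain of $V_t$ with $V_t$ removed. In particular, $J$ is a positive integer coprime to $n$. Likewise, $V_t^*\cdot V_j^*=1/n$ if $V_j$ is the last vector of this chain, and $V_t^*\cdot V_j^*=0$ if $V_j$ belongs to the other chain.

Since $e_\rho=-V_t^*-V_{\rho-1}^*$ and $e_1=V_1^*-V_0^*$, we obtain
\[
\eta=y_\rho=(V_t^*)^2=\frac Jn,\qquad y_1=\frac\iota n\quad\text{for some }\iota\in\{\pm1\}.
\]
By construction, $y\in\Z^M+\Z\cdot u/n$. Comparing the coordinates indexed by $I$ shows that $y-\eta u\in\Z^M$. Thus $ny_0$ is an integer, and
\[
ny_0\equiv Jd\pmod n,\qquad \iota\equiv Jb\equiv-J\beta\pmod n .
\]

Now $2\eta=y^2=y_0^2+\eta+k\eta^2$, that is, $(ny_0)^2=J(n-kJ)$. The two factors are coprime. Hence $J=\phi^2$, $n-kJ=\psi^2$ and $ny_0=\pm\phi\psi$ for some coprime integers $\phi\geq1$ and $\psi\geq0$. Equation \eqref{eq:linear} becomes $3ny_0=\phi^2+\psi^2-\iota$. The right-hand side is nonnegative, so $ny_0=\phi\psi$. Finally, $\phi^2d\equiv\phi\psi\pmod n$, and $\phi$ is coprime to $n$.
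\end{proof}

\subsection{Excluding the remaining solutions}

The equation $\phi^2+\psi^2-\iota=3\phi\psi$ has infinitely many solutions, given by Fibonacci numbers. We now use Proposition \ref{prop:window}(b) and (c) to exclude them, with two exceptions. Recall that $\eta=\phi^2/n\leq1/3$ and $y_0=\phi\psi/n\leq1/2$. Put
\[
l_0:=\frac{\phi d-\psi}n,\qquad l_*:=\phi l_0=\eta d-y_0 .
\]
These are positive integers, since $d>n>\psi$. From $y_0^2+k\eta^2=\eta$ and \eqref{eq:linear}, we get
\begin{equation}\label{eq:Pvalue}
P(-y_0,\eta)=1-\frac{3y_0+(k-1)\eta}2=\frac{n+\iota}{2n}.
\end{equation}

\begin{proposition}\label{prop:sign}
We have $\iota=-1$, and $n$ divides both $l_*d$ and $\psi l_0$.
\end{proposition}

\begin{proof}
We have $l_*\leq d/3\leq d-2$. By \eqref{eq:Phi}, $\phi^2\beta-l_*d=k\eta+y_0d$, which lies in $(0,d+1]$. Thus Proposition \ref{prop:window}(b) gives $\Phi(l_*,\phi^2)=0$. By \eqref{eq:Phi} and \eqref{eq:Pvalue}, this means
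\[
S_{\phi^2}(l_*d)=-\frac{n+\iota}{2n}.
\]
Lemma \ref{lem:Hermite} now shows that $\iota=-1$ and that $n$ divides $l_*d$. Finally, $l_*d=l_0\phi d\equiv l_0\psi\pmod n$.
\end{proof}

\begin{proposition}\label{prop:psi}
We have $\psi=1$.
\end{proposition}

\begin{proof}
Since $\phi^2+\psi^2+1=3\phi\psi$, we have $\psi\geq1$. Suppose $\psi\geq2$. Choose integers $z$ and $J_1$ with
\[
\phi z+\psi J_1=n,\qquad 0\leq z<\psi .
\]
Then $0<J_1\leq n/2$. Since $\phi(J_1d+z)\equiv\psi J_1+\phi z\equiv0\pmod n$, the number
\[
l_1:=\frac{J_1d+z}n-3
\]
is an integer, and $-2\leq l_1\leq d-2$. Put $l_2:=l_1+l_*$ and $J_2:=J_1+\phi^2<n$. The parameters in \eqref{eq:Phi} for $(l_1,J_1)$ and $(l_2,J_2)$ are
\[
(\lambda_1,\tau_1)=\left(-3+\frac zn,\ \frac{J_1}n\right),\qquad(\lambda_2,\tau_2)=(\lambda_1-y_0,\ \tau_1+\eta).
\]
The number $J_1\beta-l_1d=3d+k\tau_1-zd/n$ lies strictly between $0$ and $3d+k$. Hence $\Phi(l_1,J_1)=0$ by Proposition \ref{prop:window}(b).

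\begin{claim}\label{claim:outside}
We have $\Phi(l_2,J_2)\geq1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:outside}]
By \eqref{eq:Phi},
\[
J_2\beta-l_2d=3d+k\tau_2+(\phi\psi-z)\frac dn .
\]
If $\phi=1$, then $\psi=2$. Hence $\phi\psi-z\geq\phi\psi/2$ in all cases. Proposition \ref{prop:sign} gives $\psi l_0\geq n$, so $\phi d>nl_0\geq n^2/\psi$. The last term above therefore exceeds $n/2$. If $\phi\geq2$, then $n/2>k$. If $\phi=1$, then $n/2>k/2$, and $\tau_2>1/2$ because $J_2\geq(n-1)/2+1$. In both cases $J_2\beta-l_2d>3d+k$, and Proposition \ref{prop:window}(c) applies.
\end{proof}

We now bound $\Phi(l_2,J_2)$ from above. By Proposition \ref{prop:sign}, $l_2d\equiv l_1d\pmod n$. Lemma \ref{lem:Hermite} therefore gives
\[
S_{J_2}(l_2d)-S_{J_1}(l_1d)=S_{\phi^2}(l_1d-J_1\beta)\leq\frac{n-1}{2n}.
\]
By \eqref{eq:Pvalue},
\[
P(\lambda_2,\tau_2)-P(\lambda_1,\tau_1)=k\eta\tau_1-y_0\lambda_1-\frac{n+1}{2n}.
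\]
Moreover, $k\phi^2J_1-\phi\psi z=(n-\psi^2)J_1-\phi\psi z=n(J_1-\psi)$. Adding the two differences and using $\Phi(l_1,J_1)=0$, we obtain
\[
\Phi(l_2,J_2)\leq k\eta\tau_1-y_0\lambda_1-\frac1n
=\frac{(J_1-\psi)+3\phi\psi-1}n=\frac{(J_1-\psi)+\phi^2+\psi^2}n .
\]
Finally, $J_1-\psi=(k\phi^2-\phi z)/\psi\leq k\phi^2/2$, and $k/2+1<k$ because $k\geq3$. The last numerator is thus smaller than $k\phi^2+\psi^2=n$. This contradicts Claim \ref{claim:outside}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:fibonacci}, \ref{prop:sign} and \ref{prop:psi}, we have $n=k\phi^2+1$ and $\phi^2+2=3\phi$. Hence $\phi\in\{1,2\}$. Since $n$ divides $l_0$, we also have $\phi d=nl_0+1\equiv1\pmod{n^2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:classification}}\label{sec:classification}

The main step is the following.

\begin{proposition}\label{prop:line}
If $k\geq3$, then there is a plane curve $\bar A$ of degree $n$ such that $\bar A-C$ is isomorphic to $\C$.
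\end{proposition}

We assume $k\geq3$ until this proposition is proved. By Theorem \ref{thm:main}, we can write
\[
n=k\phi^2+1\geq4,\qquad \phi d=n^2s+1,\qquad \phi\in\{1,2\},\quad s\geq1 .
\]
Equation \eqref{eq:k} then gives
\begin{equation}\label{eq:Delta}
\phi^2\beta=n\Delta+1,\qquad\text{where}\quad\Delta:=\frac{\phi^2d^2-1}{n^2}=s(\phi d+1)>d .
\end{equation}

Let $G$ be the component of $Q_2$ meeting $C_0$, and put $R:=Q_2-G$. Let $n_1\in(0,n)$ be the determinant of $Q_1$ with its first component removed. Expanding $\det Q=1$ along $C_0$ gives $(n-n_1)\beta-n\det R=1$. Comparing this with \eqref{eq:Delta}, we find
\[
n-n_1=\phi^2,\qquad \det R=\Delta .
\]
In particular, $R$ is nonempty. The Hirzebruch--Jung continued fraction of $n/n_1$ gives
\begin{equation}\label{eq:Q1}
Q_1=[\,\underbrace{2,\dots,2}_{k-1},\,\phi^2+1\,].
\end{equation}
Proposition \ref{prop:line} follows from the next two propositions.

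\begin{proposition}\label{prop:A}
There is a $(-1)$-curve $A\subset X$, not contained in $D$, whose image $\bar A=\pi(A)$ has degree $n$. It is disjoint from $D-R$ and has intersection number one with each connected component of $R$.
\end{proposition}

\begin{proposition}\label{prop:connected}
The divisor $R$ is connected.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:line}]
The two propositions give $A\cdot D=1$. Hence $\bar A-C\cong A-D\cong\C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Denote the components of \eqref{eq:Q1} by $B_1,\dots,B_{k-1},\Sigma$. Contracting $C_0,B_1,\dots,B_{k-1}$ in this order turns $E$ into a smooth rational curve of self-intersection zero. Hence
\[
F:=E+kC_0+(k-1)B_1+\dots+B_{k-1}
\]
is a fiber of a $\CP^1$-fibration of $X$, and $\Sigma$ is a section.

Let $Z$ be the union of those components of the other fibers that do not meet $\Sigma$. A singular fiber can be blown down onto any of its components of multiplicity one. Thus $Z$ can be blown down to smooth points, so it is a normal crossing forest with $\det Z=1$. Counting components in two ways, we have
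\[
2+k+\#Z=\operatorname{rank}\operatorname{Pic}X=1+\#Q=k+3+\#R .
\]
Since $R$ is disjoint from $F$ and $\Sigma$, it is contained in $Z$. Hence $Z=R+A$ for a single curve $A$. This curve is not in $D$, since the components of $D-R$ are horizontal or lie in $F$.

Each connected component of $Z$ contains a $(-1)$-curve, whereas $R$ contains none. It follows that $A$ is a $(-1)$-curve and that $Z$ is a tree. Thus $A$ has intersection number one with each connected component of $R$. By construction, $A$ is disjoint from $E+C_0+Q_1$.

To compute the degree, let $H$ be the pullback of a line. The components of the chain $E+C_0+Q_1$ and those of $Z$ span orthogonal complements in $\operatorname{Pic}X\otimes\mathbb{Q}$. We have
\[
\det(C_0+Q_1)=n-n_1=\phi^2,\qquad\det(E+C_0+Q_1)=k\phi^2-n=-1 .
\]
Among all these components, $H$ has nonzero product only with $E$ and possibly $A$. Cramer's rule gives
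\[
1=H^2=\phi^2d^2-\Delta\,(H\cdot A)^2 .
\]
By \eqref{eq:Delta}, $H\cdot A=n$.

It remains to show that $A\cdot G=0$. By \eqref{eq:path}, the multiplicity of $G$ in $\pi^*C$ is $\det Q_1\cdot\det R=n\Delta$. Therefore $nd=\pi^*C\cdot A\geq n\Delta\,(A\cdot G)$. Since $\Delta>d$, we get $A\cdot G=0$.
\end{proof}

For Proposition \ref{prop:connected}, we need some information about the smallest elements of $\Gamma'$. Let $\mu=m_1/n$ be its smallest positive element.

\begin{lemma}\label{lem:mu}
Suppose $\phi=1$. Then $\mu\geq s(n-2)$. If $n\geq5$, then $\mu\geq s(n-\frac32)$.
\end{lemma}

\begin{proof}
Here $k=n-1$ and $d\equiv\beta\equiv1\pmod n$. For $J\in\{2,3\}$, take $l=Jns+J-1$. In \eqref{eq:Phi}, we have $\lambda=J-1-\tau$ and $ld\equiv J-1\pmod n$. Hence
\[
P(\lambda,\tau)=\frac{J(J+1)}2-J\tau-\frac{n\tau(1-\tau)}2,\qquad S_J(ld)=-\frac{n\tau(1-\tau)}2,
\]
and so $\Phi(l,J)=J(J-1)/2$. Also, $ld-J\beta=ns\bigl((J-1)n-J\bigr)-1$. Proposition \ref{prop:window}(a) now gives
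\[
N'\bigl(s(n-2)-1\bigr)\leq1,\qquad N'\bigl(s(2n-3)-1\bigr)\leq3 .
\]
The first inequality says that $\mu\geq s(n-2)$. Since $\beta>d$, Theorem \ref{thm:BL} gives $N'(ns)=N(d)=3$. Thus $\Gamma'$ has no element strictly between $ns$ and $s(2n-3)$. If $n\geq5$, then $2\mu\geq2s(n-2)>ns$, and so $2\mu\geq s(2n-3)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:connected}]
Suppose that $R$ is disconnected. Then $G$ is a branching component of $Q$. Hence $g\geq2$, and $G$ completes the resolution of the $(g-1)$-st Puiseux pair. Let $G$ be the exceptional curve of $p_\ell$.

The point $p_{\ell+1}$ lies on no exceptional curve other than $G$. Since $G$ meets $C_0$, all later centers also lie on $G$. Therefore $Q_1$ consists of $(-2)$-curves, and $\phi=1$ by \eqref{eq:Q1}. The multiplicity sequence of $C$ is
\[
(n\mu_1,\dots,n\mu_\ell,\underbrace{1,\dots,1}_{n}),\qquad \mu_1=\mu,\quad\mu_\ell=1,
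\]
where $(\mu_i)$ is the multiplicity sequence of a curvette of $G$. This curvette has semigroup $\Gamma'$. From $E^2=1-n$ and $K_X\cdot E=n-3$, we get
\begin{equation}\label{eq:musums}
\sum_i\mu_i^2=\Delta=n^2s^2+2s,\qquad\sum_i\mu_i=3ns .
\end{equation}

We apply Section \ref{subsec:resolution} to this curvette. Thus $R=T+R'$, where $T$ and $R'$ play the roles of $Q_1$ and $Q_2$. Put $n':=\det T\geq2$ and $\beta':=\det R'$. Let $\Gamma''$ be the semigroup of the first $g-2$ Puiseux pairs, with $\delta''$ gaps. Since $2\delta'=\sum_i\mu_i(\mu_i-1)$, equations \eqref{eq:cable} and \eqref{eq:musums} give
\begin{equation}\label{eq:prime}
n'\beta'=n^2s^2+2s,\qquad n'+\beta'-1-2\delta''n'=3ns .
\end{equation}

Suppose first that $g=2$. Then $\delta''=0$ and $n'=\mu$. Lemma \ref{lem:mu} and the inequality $m_1<d$ give $ns/2\leq\mu\leq ns$. Hence
\[
n'\beta'=\mu(3ns+1-\mu)\geq\frac{ns}2\left(\frac{5ns}2+1\right)>n^2s^2+2s,
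\]
contrary to \eqref{eq:prime}. Thus $g\geq3$.

Let $a_i$ be the multiplicity of $\bar A$ at $p_i$. Since $A$ is disjoint from $G+C_0+Q_1$, we have $a_i=0$ for $i\geq\ell$. The equalities $A^2=K_X\cdot A=-1$ and $A\cdot E=0$ give
\[
\sum_ia_i^2=n^2+1,\qquad\sum_ia_i=3n-1,\qquad\sum_ia_i\mu_i=d .
\]
Together with \eqref{eq:musums}, they imply
\begin{equation}\label{eq:distance}
\sum_{i=1}^\ell(\mu_i-sa_i)^2=s^2 .
\end{equation}

By Proposition \ref{prop:A}, the curve $\bar A$ has two branches at the cusp. One is a curvette $\gamma$ of a component of $T$, and the other is a curvette $\gamma'$ of a component of $R'$. Let $(\mu''_i)$ be the multiplicity sequence corresponding to $\Gamma''$, so that $\mu_1''\geq2$ and $\mu=n'\mu_1''$. The components of $T$ are created after the first $g-2$ Puiseux pairs have been resolved. Hence $\gamma$ has multiplicities $\alpha\mu_1''$ and $\alpha\mu_2''$ at $p_1$ and $p_2$, for some integer $\alpha\geq1$. By \eqref{eq:path}, its intersection number with a curvette of $G$ is $\alpha\beta'$. In particular, $a_1\geq\mu_1''+1\geq3$.

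\begin{claim}\label{claim:a1}
We have $a_1=n-1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:a1}]
Since $\bar A$ is irreducible of degree $n$, we have $a_1\leq n-1$. Suppose $a_1\leq n-2$. Then $n\geq5$, so $\mu\geq s(n-\frac32)$ by Lemma \ref{lem:mu}. Equation \eqref{eq:distance} gives $\mu-sa_1\leq s$. It follows that $a_1=n-2$ and $\mu_1-sa_1\geq s/2$.

Intersecting $\bar A$ and $C$ with the line through $p_1$ and $p_2$ gives $a_1+a_2\leq n$ and $\mu_1+\mu_2\leq ns$. Hence $a_i\leq2$ and $\mu_i\leq3s/2$ for $i\geq2$. Since $\sum_ia_i(a_i-1)=(n-1)(n-2)$, there are exactly $n-2$ indices $i\geq2$ with $a_i=2$. For each of them, $\mu_i-sa_i\leq-s/2$. Finally, $\mu_\ell-sa_\ell=1$. The left-hand side of \eqref{eq:distance} is therefore at least $(n-1)s^2/4+1>s^2$, a contradiction.
\end{proof}

By Claim \ref{claim:a1} and B\'ezout's theorem, $a_2\leq1$. Hence $\alpha=\mu_2''=1$, and $\gamma'$ does not pass through $p_2$. Thus $\gamma'$ is a curvette of the first exceptional curve, and $\mu_1''=n-2$. It follows that
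\[
\Gamma''=\langle n-2,n-1\rangle,\qquad2\delta''=(n-2)(n-3),\qquad\mu=(n-2)n' .
\]
Computing $\sum_ia_i\mu_i$ branch by branch gives
\[
n^2s+1=\beta'+(n-2)n' .
\]
Eliminating $\beta'$ by means of the second equation in \eqref{eq:prime}, we find $ns(n-3)=n'(n-1)(n-3)$. Since $n\geq4$, we obtain $ns=(n-1)n'$, and then $\beta'=\bigl((n-1)^2+1\bigr)n'+1$. The first equation in \eqref{eq:prime} becomes $n'(n'+1)=2s$. This is impossible, because $s<n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Suppose $\kbar=2$, so that $K_X+D$ is big. Then $K_X+D$ has positive intersection with every nonzero nef class. If $k\leq0$, then $E$ is nef and $(K_X+D)\cdot E=-1$. If $k=1$, then $E+C_0$ is nef and $(K_X+D)\cdot(E+C_0)=0$. Hence $k\geq2$. Proposition \ref{prop:line} and Theorem \ref{thm:known}(b) exclude $k\geq3$. Thus $k=2$, and Theorem \ref{thm:known}(c) applies.
\end{proof}

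\begin{proof}[Proof of Corollary \ref{cor:all}]
Combine Theorems \ref{thm:known}(a) and \ref{thm:classification} with the classifications in \cite{Kashiwara,Tono1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:negativity}]
If $k\geq3$, we saw in the proof of Proposition \ref{prop:A} that undoing the last $k$ blow-ups leaves $E$ smooth, with self-intersection zero. For any cusp, the last two multiplicities equal $1$, so undoing the last two blow-ups leaves $E$ smooth, with self-intersection $2-k$. This covers the case $k\leq2$. Hence $C$ is of nonnegative type.

Now suppose $\kbar=2$, so that $k=2$. The penultimate exceptional curve $B$ is a $(-2)$-curve which meets $C_0$ and at most one other component of $D$. The divisor $F=E+2C_0+B$ is therefore a fiber of a $\CP^1$-fibration with $F\cdot D\leq3$. Since $F$ is nef and $(2K_X+D)\cdot F<0$, we have $\kappa(X,K_X+\frac12D)=-\infty$.
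\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:lattice}}\label{sec:appendix}

We show that the function $\Phi$ bounds the squares of the characteristic vectors of $L$ from below. We begin with the coordinates belonging to the weight sequence.

\begin{lemma}\label{lem:colength}
Let $z_1,\dots,z_\rho\in\Z$ and $0\leq J<n$. Put $\tau=J/n$, $x_i=z_i-\tau w_i$ and $m=\sum_iw_iz_i$. Then
\[
\sum_{i=1}^\rho\frac{x_i(x_i+1)}2\geq S_J(-m).
\]
\end{lemma}

\begin{proof}
Put $z_i^+=\max(z_i,0)$. Passing through the points $q_i$ with virtual multiplicities $z_i^+$ imposes at most $\sum_iz_i^+(z_i^++1)/2$ linear conditions on $f\in\C\{\xi_1,\xi_2\}$. These conditions imply $\nu(f)\geq\sum_iw_iz_i^+\geq m$. Comparing with the colength of the monomial ideal $\{\nu\geq m\}$, we get
\[
\sum_i\frac{z_i(z_i+1)}2\geq\#\{(i,j)\in\N^2:in+jb<m\}\geq\sum_{j=0}^{J-1}\left\lceil\frac{m-jb}n\right\rceil .
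\]
On the other hand, \eqref{eq:weights} gives
\[
\sum_i\frac{x_i(x_i+1)}2-\sum_i\frac{z_i(z_i+1)}2
=-\tau m+\frac{\tau^2nb}2-\frac{\tau(n+b-1)}2
=-\sum_{j=0}^{J-1}\left(\frac{m-jb}n+\frac{n-1}{2n}\right).
\]
Add these two formulas, and use $\lceil x\rceil-x=\{-x\}$ and $b\equiv-\beta\pmod n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
By \eqref{eq:weights} and \eqref{eq:k},
\[
u^2=d^2+nb+k=n(\beta+b),
\]
which is divisible by $n^2$. Hence $u\in L_1$, and $L$ is integral. Since $u$ has a coordinate equal to $1$, the sublattice $L_1$ has index $n$ in both $\Z^M$ and $L$. Thus $L$ is unimodular.

By \eqref{eq:weights} and \eqref{eq:genus},
\[
\K\cdot\frac un=\frac{3d+n+b-1+k}n=\frac{\beta+b}n+2-2\delta' .
\]
This is an integer congruent to $(u/n)^2$ modulo $2$. Hence $\K\in L_1$. Since $\K$ is characteristic in $\Z^M\supset L_1$, it is also characteristic in $L$.

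Every characteristic vector of $L$ therefore has the form $\K+2x$, where $x=z-\tau u$ with $z\in L_1$, $\tau=J/n$ and $0\leq J<n$. Put
\[
l:=z_0,\qquad m:=\sum_{i=1}^\rho w_iz_i,\qquad\sigma:=\sum_{i=\rho+1}^{\rho+k}z_i .
\]
Then $x_0=l-\tau d=:\lambda$, and $-m\equiv ld+\sigma\pmod n$ because $z\in L_1$. We have
\[
\frac{(\K+2x)^2-M}8=\frac{(\lambda+1)(\lambda+2)}2+\sum_{i=1}^{\rho}\frac{x_i(x_i+1)}2+\sum_{i=\rho+1}^{\rho+k}\frac{x_i(x_i+1)}2 .
\]

The residues of $0,\beta,\dots,(J-1)\beta$ modulo $n$ are distinct, so $S_J$ changes by $\tau$ or by $\tau-1$ when its argument increases by one. By Lemma \ref{lem:colength}, the first sum is thus at least
\[
S_J(ld+\sigma)\geq S_J(ld)+\tau\sigma-\max(\sigma,0).
\]
The second sum equals
\[
\sum_{i=\rho+1}^{\rho+k}\frac{z_i(z_i+1)}2-\tau\sigma-\frac{k\tau(1-\tau)}2
\geq\max(\sigma,0)-\tau\sigma-\frac{k\tau(1-\tau)}2 .
\]
Adding these estimates and using \eqref{eq:Phi} and Proposition \ref{prop:window}(a), we obtain
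\[
\frac{(\K+2x)^2-M}8\geq P(\lambda,\tau)+S_J(ld)=\Phi(l,J)\geq0 .
\]
Theorem \ref{thm:Elkies} now shows that $L\cong\Z^M$.
\end{proof}

\end{document}
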